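\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Ocal{{\mathcal O}}
\def\ofrak{{\mathfrak o}}
\def\ssm{\smallsetminus}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand\disc{\operatorname{disc}}
\newcommand\NS{\operatorname{NS}}
\newcommand\Br{\operatorname{Br}}
\newcommand\hgt{\operatorname{ht}}
\newcommand\cost{\operatorname{cost}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Discriminants of Fermat lattices]{Lattice walks and Shioda's
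discriminant conjecture for Fermat hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the complex Fermat hypersurface of degree $m\ge 3$ and even
dimension $n$. We compute, for all $m$ and $n$, the discriminant of the
primitive sublattice of $H_n(X)$ determined by the standard linear subspaces
of $X$. For $m$ prime this is the full lattice of Hodge classes. For $n=2$
and $m$ prime to $6$ it is the N\'eron--Severi lattice, and the discriminant
is $m^{3(m-3)^2}$, as Shioda conjectured in 1987. We also show that the lines
and the Aoki--Shioda curves need not generate the N\'eron--Severi group over
the integers when they do so over the rationals.
\end{abstract}

\section*{Introduction}

Let $X\subset\PP^{n+1}$ be the complex Fermat hypersurface of degree $m\ge 3$
and even dimension $n\ge 2$, and let $\Lambda\subset H_n(X)$ be the primitive
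closure of the span of its standard linear subspaces of dimension $n/2$. Our
main theorem \ref{thm:main} expresses the discriminant of $\Lambda$ in terms
of numbers of walks with $n+2$ steps in a lattice of rank
$\lfloor (m-1)/2\rfloor$. For a surface of degree prime to $6$ it gives
\[
\disc\NS(X)=m^{3(m-3)^2}
\]
(Corollary \ref{cor:surface}), which was conjectured by Shioda
\cite{shioda87}. When $m$ is prime, it gives the discriminant of the lattice
of Hodge classes in every dimension (Corollary \ref{cor:hodge}).

As far as we know, these discriminants had only been obtained by computer, for
finitely many pairs $(n,m)$. Sch\"utt, Shioda and van Luijk \cite{ssvl} found
the conjectured value as the Gram determinant of a rational basis of lines for
all odd $m\le 81$. Degtyarev \cite{degtyarev} then proved that the lines span a
primitive sublattice in every degree. In higher dimension, the span of the
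linear subspaces was studied by Degtyarev and Shimada \cite{ds}, and Aljovin,
Movasati and Villaflor \cite{amv} computed its elementary divisors in a number
of cases. We compare our formula with their results in Example
\ref{ex:fourfold}.

The proof starts from Pham's description of the primitive homology as a cyclic
module over a group ring, which we recall in Section \ref{sect:lattice}. This
turns the problem into finding the discriminant of the ring of integral
polynomial functions on a finite set of characters. We replace the roots of
unity by independent variables and write down a basis of that ring whose table
of values is triangular. To prove that it is a basis, it suffices to compare
orders of vanishing where two of the roots collide. This comes down to two
statements about walks on a line, which are proved in Section
\ref{sect:line}. The argument is modelled on the classical method for
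determinant formulas in representation theory, and the exponents we find have
the shape of those of Parthasarathy, Ranga Rao and Varadarajan \cite{prv}. We
use no result from that theory.

The same description of the homology answers a second question of Shioda,
recorded in \cite[\S 5]{survey}. It asks whether the known explicit curves
which generate $\NS(X)\otimes\QQ$ also generate $\NS(X)$ when $m$ is not prime
to $6$. Proposition \ref{prop:curves} shows that they need not, for instance
when $m=9$.

\section{The Fermat lattice as a module over a group ring}\label{sect:lattice}

We write $n=2k$, $N=n+2$ and $\zeta=\exp(2\pi\sqrt{-1}/m)$, and take
$x_1^m+\cdots+x_N^m=0$ as the equation of $X$. The group $H:=H_n(X;\ZZ)$ is
torsion free and its intersection form is unimodular. Let $h\in H$ be the
class of a linear section, so that $h\cdot h=m$, and let $P:=h^\perp$ be the
primitive homology.

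For a partition $J$ of $\{1,\dots,N\}$ into $k+1$ pairs $\{i,j\}$, and a choice
of an $m$th root $\eta_{ij}$ of $-1$ for each pair, the equations
$x_i=\eta_{ij}x_j$ define a $k$-plane $L_{J,\eta}\subset X$. These are the
\emph{standard linear subspaces}. We put
\[
\Lambda:=H\cap\textstyle\sum_{J,\eta}\QQ[L_{J,\eta}].
\]
Note that $h\cdot[L_{J,\eta}]=1$ and that $h$ is a sum of $m$ such classes.

The group $G:=\mu_m^N/\mu_m$ has order $m^{N-1}$ and acts on $X$. Let $t_i\in G$
be the element that multiplies $x_i$ by $\zeta$. We identify a character $\chi$
of $G$ with the tuple of its values $\chi_i=\chi(t_i)\in\mu_m$, whose product is
$1$. Let $A$ be the set of characters with all $\chi_i\ne1$. Let $B\subset A$
consist of those for which there is a partition $J$ with $\chi_i\chi_j=1$ for
all $\{i,j\}\in J$. Finally, put
\[
\theta:=(1-t_1)\cdots(1-t_N)\in\ZZ G .
\]

We need the following consequence of Pham's work \cite{pham}: \emph{there is an
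$e\in P$ which generates $P$ as a $\ZZ G$-module and satisfies
$\sum_{g\in G}(e\cdot ge)g=\pm\theta$.} Pham proves this for the affine Fermat
variety, see \cite[Prop.~2.1]{looijenga10}, and the homology of that variety
maps onto $P$, see \cite[Lemma 1.1]{looijenga26}. (The relations for $e$ given
in \cite{looijenga10} are corrected in \cite{looijenga26}. We do not use them.)
By orthogonality of characters, it follows that for $f,f'\in\ZZ G$,
\begin{equation}\label{eqn:form}
fe\cdot f'e=\pm\, m^{1-N}\sum_{\chi\in A}
\chi(f)\,\overline{\chi(f')}\,\chi(\theta).
\end{equation}

For a subset $S\subset A$ that is stable under the Galois group of
$\QQ(\zeta)$, let $\Ocal(S)$ be the image of $\ZZ G$ in $\CC^S$. This is an order
of rank $|S|$ in a product of cyclotomic fields. The absolute value of its
discriminant is the positive integer
\[
\Delta(S):=|\det(\chi(f_j))|^2,
\]
where $\chi$ runs over $S$ and $(f_j)$ is a $\ZZ$-basis of $\Ocal(S)$.

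The form on $P$ is nondegenerate and $\chi(\theta)\neq0$ for $\chi\in A$. So
\eqref{eqn:form} shows that $f\mapsto fe$ induces an isomorphism
$\Ocal(A)\cong P$. Let $P_S\subset P\otimes\QQ$ be the subspace of functions
supported in $S$. Its orthogonal complement in $P\otimes\QQ$ is $P_{A\ssm S}$.
We put $\Lambda_S:=H\cap(\QQ h\oplus P_S)$.

\begin{lemma}\label{lemma:order}
The intersection pairing identifies $\Ocal(S)$ with the dual of
$\Lambda_S/\ZZ h$, and
\[
|\disc\Lambda_S|=
\frac{m^{1+(N-1)|S|}}{\Delta(S)\prod_{\chi\in S}|\chi(\theta)|}.
\]
\end{lemma}

\begin{proof}
Since $H$ is unimodular and $\Lambda_S$ is primitive and nondegenerate,
orthogonal projection onto $\Lambda_S\otimes\QQ$ maps $H$ onto the dual lattice
$\Lambda_S^\vee$. The projection preserves the product with $h$, because
$h\in\Lambda_S$. It therefore maps $P$ onto $M:=\Lambda_S^\vee\cap h^\perp$,
which is the dual of $\Lambda_S/\ZZ h$.

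On $P\cong\Ocal(A)$ the projection is restriction to $S$. Hence
$M\cong\Ocal(S)$, with the form obtained from \eqref{eqn:form} by summing over
$S$ only. This gives
\[
|\disc M|=m^{-(N-1)|S|}\,\Delta(S)\textstyle\prod_{\chi\in S}|\chi(\theta)|.
\]
The lattice $\Lambda_S^\vee$ is generated by $M$ and the projection of a
standard linear subspace. The component of the latter orthogonal to $M$ is
$h/m$, which has self-intersection $1/m$. So
$|\disc\Lambda_S|^{-1}=|\disc\Lambda_S^\vee|=|\disc M|/m$.
\end{proof}

The next lemma goes back to Shioda \cite{shioda79} and Ran \cite{ran}. We
include its short proof.

\begin{lemma}\label{lemma:linear}
We have $\Lambda=\Lambda_B$.
\end{lemma}

\begin{proof}
The subspace $L_{J,\eta}$ is preserved by $t_it_j$ for every $\{i,j\}\in J$.
So its class lies in $\QQ h\oplus P_B$.

Conversely, fix $J$. The group $G$ permutes the $L_{J,\eta}$ through a quotient
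$\mu_m^{k+1}$ that acts simply transitively. Two of these subspaces have
intersection number $(1-(1-m)^c)/m$, where $c$ is the number of pairs on which
the two choices of $\eta$ agree (see \cite[\S 3.1]{amv}). With $Y$ the
$m\times m$ matrix all of whose entries are $1$, their Gram matrix is thus
\[
m^{-1}\big(Y^{\otimes(k+1)}-(Y-mI)^{\otimes(k+1)}\big).
\]
A character $\chi\in A$ that is paired by $J$ is a character of $\mu_m^{k+1}$
which is nontrivial on each factor. On the corresponding eigenvector the Gram
matrix has eigenvalue $(-m)^k\ne0$. So that eigenvector has nonzero image in
$H\otimes\CC$, and the image spans the $\chi$-eigenline.
\end{proof}

\section{Two lemmas about walks on a line}\label{sect:line}

In this section $E$ is either $\{-1,1\}$ or $\{-1,0,1\}$, and $q:=|E|$. Let
$u_j(\ell)$ be the number of $x\in E^\ell$ with $x_1+\cdots+x_\ell=j$. We fix an
$\ell\ge0$ for which the set $E^\ell_0$ of sequences with sum zero is nonempty.
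Then $\nu:=(q-1)\ell/2$ is an integer, and we put
\[
\kappa:=\nu\, u_0(\ell)-\sum_{j>0}u_j(\ell).
\]
We show that $\kappa$ is both the total cost of the closed walks and a lower
bound for an order of vanishing.

Fix $\delta$ with $0<\delta<\frac12$. For $x\in E^\ell$, put
$y_i:=x_1+\cdots+x_i$. The \emph{cost} of $x$ is the number of pairs $(i,x')$
with $1\le i\le\ell$, $x'\in E$ and
\[
|y_{i-1}+x'-\delta|<|y_{i-1}+x_i-\delta|.
\]
So at each step we count the alternatives that would have ended closer to
$\delta$.

\begin{lemma}\label{lemma:cost}
We have $\sum_{x\in E_0^\ell}\cost(x)=\kappa$.
\end{lemma}

\begin{proof}
If $y_{i-1}\ne0$, then the $i$th step contributes
$\frac{q-1}{2}(1+|y_i|-|y_{i-1}|)$ to the cost. If $y_{i-1}=0$, the steps are
ranked in the order $0,1,-1$, with $0$ omitted when $q=2$. The same expression
is then correct for $x_i=-1$ and is too large by $1$ for $x_i\ge0$. Summing over
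$i$, we find for $x\in E^\ell_0$ that
\[
\cost(x)=\nu-\#\{i: y_{i-1}=0,\ x_i\ge0\}.
\]
We must therefore show that the number of pairs $(x,i)$ with $x\in E_0^\ell$,
$y_{i-1}=0$ and $x_i\ge0$ equals $\sum_{j>0}u_j(\ell)$. The number of such pairs
is
\begin{equation}\label{eqn:marked}
\sum_{i=1}^\ell u_0(i-1)\big(u_0(\ell-i)+u_1(\ell-i)\big).
\end{equation}
This is also correct for $q=2$, because then $\ell$ is even and so
$u_0(i-1)u_0(\ell-i)=0$.

On the other hand, a walk with positive endpoint is at $0$ for the last time
after some number $i-1$ of steps. It then takes the step $1$ and stays positive
during the remaining $\ell-i$ steps. By the reflection principle, the number of
ways to take these remaining steps is
\[
\sum_{j\ge0}\big(u_j(\ell-i)-u_{j+2}(\ell-i)\big)=u_0(\ell-i)+u_1(\ell-i).
\]
So $\sum_{j>0}u_j(\ell)$ is given by \eqref{eqn:marked} as well.
\end{proof}

\begin{lemma}\label{lemma:colength}
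Let $\ofrak$ be a discrete valuation ring that contains $\QQ$, with uniformizer
$\pi$. The functions $x\mapsto\varphi(\pi x_1,\dots,\pi x_\ell)$, where
$\varphi$ is a polynomial with coefficients in $\ofrak$, form a submodule of
$\ofrak^{E_0^\ell}$ of colength at least $\kappa$.
\end{lemma}

\begin{proof}
Let $V_j\subset\QQ^{E_0^\ell}$ be the space of restrictions of rational
polynomials of degree $\le j$. The submodule in question is
$\sum_j\pi^j\ofrak V_j$. By choosing a basis adapted to the filtration $(V_j)$,
we see that its colength is $\sum_{j\ge0}(u_0(\ell)-\dim V_j)$.

Let $U_j\subset\QQ^{E^\ell}$ be defined in the same way, with $U_{-1}=0$. The
associated graded algebra is $\QQ[x_1,\dots,x_\ell]/(x_1^q,\dots,x_\ell^q)$,
which is the cohomology ring of $(\PP^{q-1})^\ell$. Let $d_j$ be the dimension of
its part of degree $j$. By the hard Lefschetz theorem, multiplication by
$\omega:=x_1+\cdots+x_\ell$ is injective on the graded parts of degree $<\nu$.
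Hence it is injective on $U_{j-1}$ for $j\le\nu$. Since
$\omega U_{j-1}\subset U_j$ restricts to zero on $E_0^\ell$, we get
\[
\dim V_j\le\dim U_j-\dim U_{j-1}=d_j\qquad(j\le\nu).
\]
Now $d_j=u_{\ell-2j}(\ell)$ if $q=2$ and $d_j=u_{\ell-j}(\ell)$ if $q=3$. In
both cases $d_0+\cdots+d_{\nu-1}=\sum_{j>0}u_j(\ell)$. So the colength is at
least $\sum_{j<\nu}(u_0(\ell)-d_j)=\kappa$.
\end{proof}

\section{The discriminant}\label{sect:disc}

Put $r:=\lfloor(m-1)/2\rfloor$ and let $\eps_1,\dots,\eps_r$ be the standard
orthonormal basis of $\ZZ^r$. A \emph{step} is one of the vectors $\pm\eps_a$ or,
if $m$ is even, the zero vector. There are thus $m-1$ steps. A \emph{walk} is a
sequence of $N$ steps, and its \emph{endpoint} is their sum. It is
\emph{closed} if its endpoint is $0$. Let $W(\lambda)$ be the number of walks
with endpoint $\lambda$. For nonzero $\alpha\in\ZZ^r$ we put
\[
\sigma(\alpha):=\sum_{j\ge1}W(j\alpha).
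\]
This number is invariant under signed permutations of the coordinates. We
abbreviate
\[
b:=W(0),\qquad \sigma_1:=\sigma(\eps_1),\qquad \sigma_2:=\sigma(2\eps_1),
\qquad \sigma_{11}:=\sigma(\eps_1+\eps_2).
\]
If $r=1$, then $\sigma_{11}$ drops out of the formulas below and may be given
any value.

\begin{theorem}\label{thm:main}
The lattice $\Lambda$ has rank $b+1$. When $m$ is odd,
\[
|\disc\Lambda|=m^{\,1-b+(r-1)\sigma_{11}+\sigma_2}.
\]
When $m$ is even,
\[
|\disc\Lambda|=m^{1-b}\,\big(4m^{r-2}\big)^{\sigma_{11}}\,
(m/2)^{\sigma_1+\sigma_2}.
\]
\end{theorem}

We prove this in Section \ref{sect:proof}, and first draw some consequences.

\begin{corollary}\label{cor:surface}
On the Fermat surface of degree $m\ge3$, the $3m^2$ lines span a lattice of
discriminant
\[
m^{3(m-3)^2}\quad(m\text{ odd}),\qquad\qquad
-2^{-6}\,m^{3(m-3)^2+3}\quad(m\text{ even}).
\]
In particular, $\disc\NS(X)=m^{3(m-3)^2}$ for all $m$ prime to $6$.
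\end{corollary}

\begin{proof}
By Degtyarev's theorem \cite{degtyarev}, the span of the lines is primitive, so
it equals $\Lambda$. For $m$ prime to $6$ it has finite index in $\NS(X)$ by
\cite{shioda82}, and so $\Lambda=\NS(X)$. The relevant numbers of walks with four
steps are as follows.
\[
\begin{array}{c|cc}
\lambda & W(\lambda),\ m\text{ odd} & W(\lambda),\ m\text{ even}\\ \hline
0 & 12r^2-6r & 12r^2+6r+1\\
\eps_1 & 0 & 24r-8\\
2\eps_1 & 12r-8 & 12r-2\\
3\eps_1 & 0 & 4\\
4\eps_1 & 1 & 1\\
\eps_1+\eps_2 & 24r-24 & 24r-12\\
2\eps_1+2\eps_2 & 6 & 6
\end{array}
\]
For $m=2r+1$ we get $\sigma_2=12r-7$ and $\sigma_{11}=24r-18$. The exponent of
$m$ is then $12(r-1)^2=3(m-3)^2$. For $m=2r+2$ we get $\sigma_1=36r-5$,
$\sigma_2=12r-1$ and $\sigma_{11}=24r-6$. The exponent of $m$ is then
$12r^2-12r+6=3(m-3)^2+3$, and that of $2$ is
$2\sigma_{11}-\sigma_1-\sigma_2=-6$. The sign of the discriminant is $(-1)^b$ by
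the Hodge index theorem.
\end{proof}

The standard linear subspaces span the rational Hodge classes in $H\otimes\QQ$
if $m$ is prime, if $m=4$, or if all prime divisors of $m$ exceed $n+2$
(\cite{ran}, \cite{shioda79}, \cite[Thm.~A]{aoki}). Since $H$ is unimodular, we
obtain:

\begin{corollary}\label{cor:hodge}
For these $m$, Theorem \ref{thm:main} gives the absolute value of the
discriminant of the lattice of integral Hodge classes in $H_n(X)$, and also that
of its orthogonal complement, the transcendental lattice.\hfill$\square$
\end{corollary}

\begin{example}[Fourfolds]\label{ex:fourfold}
For $n=4$ and $m$ odd one finds
\begin{gather*}
b=120r^3-180r^2+80r,\qquad \sigma_2=180r^2-300r+142,\\
\sigma_{11}=360r^2-720r+440,
\end{gather*}
and hence
\[
|\disc\Lambda|=m^{30(m-3)^3+30(m-3)+3}.
\]
This is $3^3$ for the cubic and $5^{303}$ for the quintic fourfold. For the
quartic fourfold, $(b,\sigma_1,\sigma_2)=(141,294,112)$ and we get $2^{126}$. For
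the sextic, $(b,\sigma_1,\sigma_2,\sigma_{11})=(1001,1494,532,920)$ and we get
$2^{840}3^{1026}$.

These four values, and those of Corollary \ref{cor:surface} for $3\le m\le14$,
agree in absolute value with the products of the elementary divisors in Table 1
of \cite{amv}.
\end{example}

The discriminant of the N\'eron--Severi lattice enters the Artin--Tate formula,
and so we can also determine the order of a Brauer group.

\begin{corollary}
Let $m$ be prime to $6$, let $p\equiv1\pmod m$ be a prime and let $X_p$ be the
Fermat surface of degree $m$ over $\FF_p$. Then
\[
|\Br X_p|=p^{\binom{m-1}{3}}\,m^{-3(m-3)^2}\prod_{\beta\ne p}(1-\beta/p),
\]
where $\beta$ runs over the eigenvalues of Frobenius on $H^2$ other than $p$,
counted with multiplicity.
\end{corollary}

\begin{proof}
For such $p$ the geometric Picard number does not increase under reduction
\cite[\S 4]{ssvl}. The index of $\NS(X)$ in the geometric N\'eron--Severi group
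of $X_p$ is a power of $p$ by \cite[Prop.~3.6]{mp}. Its square divides
$\disc\NS(X)$, which is a power of $m$, so the index is $1$. The lines are
defined over $\FF_p$, and thus $\NS(X_p)=\NS(X)$. The Tate conjecture holds for
$X_p$ \cite{sk}, and hence so does the Artin--Tate formula \cite{milne}. It
remains to substitute $p_g=\binom{m-1}{3}$ and Corollary \ref{cor:surface}.
\end{proof}

If $m$ is not prime to $6$ and $m>4$, then $\NS(X)$ has larger rank than
$\Lambda$. Aoki and Shioda \cite{as} found additional curves. For odd $m=3d>3$
these are the irreducible curves
\begin{equation}\label{eqn:curve}
x_1^d+x_2^d+x_3^d=0,\qquad x_4^3=c\,x_1x_2x_3\qquad(c^d=-3)
\end{equation}
and their images under $G$ and the permutations of the coordinates. Together
with the lines they generate $\NS(X)\otimes\QQ$ unless $m$ has one of finitely
many exceptional divisors, all of which lie between $12$ and $180$. In
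particular they do so for $m=9$.

\begin{proposition}\label{prop:curves}
If $m>3$ is odd and divisible by $3$, then the lines and these curves do not
generate $\NS(X)$.
\end{proposition}

\begin{proof}
We have $\NS(X)=\Lambda_S$, where $S\subset A$ is the set of characters
$(\zeta^{a_1},\dots,\zeta^{a_4})$ for which the fractional parts of the $ua_i/m$
add up to $2$ for every $u$ prime to $m$ \cite{shioda82}. Let $\rho$ be a
primitive cube root of unity. If $\xi\in\mu_m$ and $\xi^3\neq1$, then $S$
contains
\[
\chi:=(\xi,\rho\xi,\rho^2\xi,\xi^{-3}).
\]

The curve \eqref{eqn:curve} is preserved by $t_1^3t_4$, $t_2^3t_4$ and
$t_3^3t_4$. No character $\psi\in B$ is trivial on these three elements. For we
have $\psi_4=\psi_i^{-1}$ for some $i\le3$, and then $\psi_i^3\psi_4=\psi_i^2\ne1$,
because $m$ is odd. It follows that $\chi\notin B$, and that modulo $\QQ h$ the
classes of all our curves lie in $P_{S\ssm B}$. The classes of the lines lie in
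$P_B$ modulo $\QQ h$.

Suppose that these classes generate $\NS(X)$. Then $\Lambda_S/\ZZ h$ is stable
under the orthogonal projection $P_S\to P_B$, and hence so is its dual, which is
$\Ocal(S)$ by Lemma \ref{lemma:order}. Applying the projection to $1$, we find
an $f\in\ZZ G$ that takes the value $1$ on $B$ and the value $0$ on $S\ssm B$.

If $9$ divides $m$, put $p=3$, take $\xi$ of order $9$ and let
$\chi'=(\rho,\rho^2,\rho,\rho^2)$. Otherwise, take $\xi$ of prime order $p>3$ and
let $\chi'=(\xi,\rho,\rho^2,\xi^{-1})$. In both cases $\chi'\in B$ and the order
of $\chi/\chi'$ is a power of $p$. So $\chi(f)=0$ and $\chi'(f)=1$ are congruent
modulo a prime of $\ZZ[\zeta]$ above $p$, a contradiction.
\end{proof}

\begin{remark}
We do not determine the index in Proposition \ref{prop:curves}, nor the
structure of the discriminant group of $\Lambda$. For $n>2$, Theorem
\ref{thm:main} concerns the primitive closure of the span of the standard linear
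subspaces. It neither uses nor proves the conjecture in \cite{ds} that this span
is primitive.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

By Lemmas \ref{lemma:order} and \ref{lemma:linear} we must compute $\Delta(B)$.
We first treat the roots of unity as variables. Let
$R:=\ZZ[z_1^{\pm1},\dots,z_r^{\pm1}]$. This is a unique factorization domain
whose units are the monomials up to sign. To every step $s$ we attach an element
$z(s)\in R$ by
\[
z(\pm\eps_a):=z_a^{\pm1},\qquad z(0):=-1 .
\]
For a polynomial $F\in R[T_1,\dots,T_N]$ and a walk $w=(s_1,\dots,s_N)$, we write
$F(w)$ for $F(z(s_1),\dots,z(s_N))$.

The substitution $z_a=\zeta^a$ makes $s\mapsto z(s)$ a bijection from the set of
steps onto $\mu_m\ssm\{1\}$. It identifies the closed walks with the elements of
$B$. (If $m$ is even, a closed walk has an even number of zero steps, because $N$
is even.) In particular $|B|=b$, which gives the rank of $\Lambda$.

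\subsection*{A triangular system of polynomials}
Choose $\gamma=(\gamma_1,\dots,\gamma_r)$ with
$\frac14>\gamma_1>\cdots>\gamma_r>0$. For $\lambda\in\ZZ^r$, the distances
$|\lambda+s-\gamma|$ are different for different steps $s$. Indeed, equality for
$s\ne s'$ would make $\la s-s',\gamma\ra$ an integer or, if $s$ or $s'$ is zero,
a half-integer, and our choice of $\gamma$ excludes this. So we get a total order
on the steps by putting
\[
s<_\lambda s'\iff|\lambda+s-\gamma|<|\lambda+s'-\gamma| .
\]
For a walk $w=(s_1,\dots,s_N)$, write $\lambda_i:=s_1+\cdots+s_i$ and
\[
F_w:=\prod_{i=1}^N\ \prod_{s<_{\lambda_{i-1}}s_i}\big(T_i-z(s)\big).
\]
This is Newton interpolation along a tree, as in \cite{cm}, but with an order
that depends on the position reached.

We order the walks lexicographically: $w'<w$ if $s'_i<_{\lambda_{i-1}}s_i$ at the
first place $i$ where they differ. Then $F_w(w')=0$ for $w'<w$. So the matrix
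$(F_w(w'))$, indexed by the closed walks, is triangular with determinant
\[
D:=\prod_{w\text{ closed}}F_w(w)\neq0 .
\]

Up to a unit, $D$ is a product of primes $\pi$ that divide some difference
$z(s)-z(s')$. We call two steps \emph{$\pi$-equivalent} if $\pi$ divides this
difference. For distinct equivalent steps it does so exactly once. The table
below lists these primes (with $a<c$), a vector $\alpha_\pi$ for each of them,
and the equivalence classes with more than one element.
\[
\begin{array}{l|c|l}
\pi & \alpha_\pi & \text{classes}\\ \hline
z_a-z_c & \eps_a-\eps_c & \{\eps_a,\eps_c\},\ \{-\eps_a,-\eps_c\}\\
z_az_c-1 & \eps_a+\eps_c & \{\eps_a,-\eps_c\},\ \{-\eps_a,\eps_c\}\\
z_a-1 & 2\eps_a & \{\eps_a,-\eps_a\}\\
z_a+1\ \ (m\text{ odd}) & 2\eps_a & \{\eps_a,-\eps_a\}\\
z_a+1\ \ (m\text{ even}) & \eps_a & \{\eps_a,0,-\eps_a\}
\end{array}
\]

\begin{proposition}\label{prop:basis}
The restrictions of the $F_w$, with $w$ closed, form an $R$-basis of the ring of
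functions on the set of closed walks that are induced by $R[T_1,\dots,T_N]$. Up
to a unit of $R$, we have
\begin{equation}\label{eqn:D}
D^2=\prod_{w\ \mathrm{closed}}\ \prod_{i=1}^N\ \prod_{s\ne s_i}
\big(z(s_i)-z(s)\big)\ \cdot\ \prod_\pi\pi^{-2\sigma(\alpha_\pi)},
\end{equation}
where $\pi$ runs over the primes in the table.
\end{proposition}

\begin{proof}
Fix one of the primes $\pi$. Write $\alpha$ for $\alpha_\pi$ and $v$ for the
$\pi$-adic valuation. The localization $\ofrak$ of $R$ at $(\pi)$ is a discrete
valuation ring that contains $\QQ$. We call a step \emph{active} if it lies in
one of the listed classes.

Define a linear form $\hgt$, the \emph{height}, as $\la\,\cdot\,,\alpha\ra$ in
the first two rows of the table and as $\la\,\cdot\,,\eps_a\ra$ in the others.
It vanishes on the inactive steps. It maps each listed class bijectively onto
$E$, where $E=\{-1,0,1\}$ in the last row and $E=\{-1,1\}$ otherwise. As before
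we put $q:=|E|$. Equivalent steps differ by an integral multiple of $\alpha$, and
$\delta:=\hgt(\gamma)$ satisfies $0<\delta<\frac12$.

Call two walks equivalent if they are so step by step. By a \emph{cluster} we
mean an equivalence class of walks that contains a closed walk. Let $C$ be a
cluster, and suppose its walks have $\ell$ active steps. Taking the heights of
the active steps identifies $C$ with $E^\ell$. Every walk in $C$ has its endpoint
in $\ZZ\alpha$. So the closed walks in $C$ correspond to $E_0^\ell$, and the
walks that end at a positive multiple of $\alpha$ correspond to the sequences
with positive sum.

Conversely, every walk with endpoint $j\alpha$, $j\ge1$, lies in a cluster. For
it has a step of height $1$, and replacing this by a suitable equivalent step
subtracts $\alpha$ from the endpoint. We can repeat this until the walk is
closed.

Let $\kappa(C)$ be the number $\kappa$ that Section \ref{sect:line} attaches to
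$(E,\ell)$. Let $a(\pi)$ be the total number of active steps in all closed walks.
The preceding two paragraphs show that
\begin{equation}\label{eqn:kappa}
\sum_C\kappa(C)=\tfrac{q-1}{2}\,a(\pi)-\sigma(\alpha).
\end{equation}

We next compute $v(D)$. If $s$ and $s'$ are equivalent, then $\lambda+s-\gamma$
and $\lambda+s'-\gamma$ have the same component orthogonal to $\alpha$. Hence
\[
s<_\lambda s'\iff
|\hgt(\lambda)+\hgt(s)-\delta|<|\hgt(\lambda)+\hgt(s')-\delta| .
\]
The inactive steps do not change the height. So for $w\in C$, the valuation
$v(F_w(w))$ is the cost of the corresponding element of $E^\ell$. Lemma
\ref{lemma:cost} now gives
\begin{equation}\label{eqn:vD}
v(D)=\sum_C\kappa(C).
\end{equation}
The valuation of $\prod_{s\ne s_i}(z(s_i)-z(s))$ is $q-1$ if $s_i$ is active and
$0$ if it is not. So by \eqref{eqn:kappa} and \eqref{eqn:vD}, the two sides of
\eqref{eqn:D} have the same valuation at $\pi$. They involve no primes other than
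those in the table, and this proves \eqref{eqn:D}.

On each listed class, $z(s)$ is a polynomial in $\pi\hgt(s)$ with coefficients in
$\ofrak$. For $q=2$ this holds because $2$ is invertible in $\ofrak$ and the two
values are congruent modulo $\pi$. For $q=3$, where $\pi=z_a+1$, it follows from
the identity
\[
z(s)=-1+\frac{z_a-1}{2z_a}\,\pi\hgt(s)+\frac{1}{2z_a}\,\big(\pi\hgt(s)\big)^2 .
\]
The restriction of any $F\in R[T_1,\dots,T_N]$ to the closed walks in $C$
therefore lies in the submodule of Lemma \ref{lemma:colength}, which has colength
at least $\kappa(C)$. The clusters partition the closed walks. It follows that
for \emph{any} $b$ polynomials, the determinant of their values on the closed
walks has valuation at least $\sum_C\kappa(C)=v(D)$.

This holds for every prime $\pi$ dividing $D$, so all these determinants are
divisible by $D$ in $R$. By Cramer's rule, the restriction of any polynomial is
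then an $R$-linear combination of the restrictions of the $F_w$ with $w$ closed.
These are linearly independent because $D\ne0$.
\end{proof}

\subsection*{Specialization}
We now substitute $z_a=\zeta^a$ and keep the notation $D$ and $\pi$ for the
resulting complex numbers. The units of $R$ acquire absolute value $1$. Put
\begin{gather*}
c_-:=\prod_a|\zeta^a-1|^2,\qquad c_+:=\prod_a|\zeta^a+1|^2,\\
c_{11}:=\prod_{a<c}|\zeta^a-\zeta^c|^2\,|\zeta^{a+c}-1|^2,
\end{gather*}
where the indices run from $1$ to $r$.

\begin{lemma}\label{lemma:constants}
The triple $(c_-,c_+,c_{11})$ equals $(m,1,m^{r-1})$ if $m$ is odd and
$(m/2,m/2,4m^{r-2})$ if $m$ is even.
\end{lemma}

\begin{proof}
The values of $c_\pm$ follow by evaluating at $T=\mp1$ the polynomial with roots
$\zeta^{\pm a}$. This is $(T^m-1)/(T-1)$ for odd $m$ and $(T^m-1)/(T^2-1)$ for
even $m$. For $\xi\in\mu_m\ssm\{1\}$ we have
\begin{equation}\label{eqn:derivative}
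\prod_{\xi'\in\mu_m\ssm\{1,\xi\}}|\xi-\xi'|=\frac{m}{|1-\xi|}.
\end{equation}
The product of these numbers over all $\xi$ is $m^{m-2}$. Grouping its factors
according to the table, we see that it also equals $c_{11}^2c_-c_+$ for odd $m$
and $c_{11}^2c_-c_+^3$ for even $m$. This determines $c_{11}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Q:=\prod_\pi|\pi|^{2\sigma(\alpha_\pi)}$. By the table and Lemma
\ref{lemma:constants},
\[
Q=c_{11}^{\sigma_{11}}c_-^{\sigma_2}c_+^{\sigma_1}=
\begin{cases}
m^{(r-1)\sigma_{11}+\sigma_2} & (m\text{ odd}),\\[2pt]
(4m^{r-2})^{\sigma_{11}}(m/2)^{\sigma_1+\sigma_2} & (m\text{ even}).
\end{cases}
\]
(For odd $m$ the exponent of $c_+=1$ does not matter.) From \eqref{eqn:D} and
\eqref{eqn:derivative} we get
\[
|D|^2=\frac{m^{Nb}}{Q\,\prod_{\chi\in B}|\chi(\theta)|}.
\]
This is a positive rational number, because $B$ is Galois stable.

By Proposition \ref{prop:basis}, the specialized $F_w$ with $w$ closed generate
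$\ZZ[\zeta]\otimes\Ocal(B)$ over $\ZZ[\zeta]$. There are $b$ of them, so they
form a basis. Hence $|D|^2=u\bar u\,\Delta(B)$ for some unit $u$ of $\ZZ[\zeta]$.
The unit $u\bar u$ is then a positive rational number and so equals $1$. Thus
$\Delta(B)=|D|^2$, and Lemmas \ref{lemma:order} and \ref{lemma:linear} give
\[
|\disc\Lambda|=\frac{m^{1+(N-1)b}}{m^{Nb}}\,Q=m^{1-b}\,Q .\qedhere
\]
\end{proof}

\end{document}
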